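\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{defn}[thm]{Definition}

\renewcommand{\labelenumi}{(\roman{enumi})}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\E{\mathcal{E}}
\def\lk{\mathrm{lk}}

\title[Almost embeddings of 2-complexes]
{Almost embeddings of 2-complexes in 4-space and Hilbert's tenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to every integer polynomial a finite $2$-complex that almost
embeds in $\mathbf{R}^4$ if and only if the polynomial has a rational zero.
Combined with the recent negative solution of Hilbert's tenth problem over
$\mathbf{Q}$, this shows that almost embeddability of $2$-complexes in
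$\mathbf{R}^4$ is undecidable; it was previously known to be NP-hard.
Using only Matiyasevich's theorem, we also show that the existence of a
piecewise linear embedding with prescribed linking numbers is undecidable,
even for one fixed $2$-complex.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that the almost embedding problem for
$2$-complexes in $\R^4$ is as hard as finding rational points on an arbitrary
variety.

A continuous map from a simplicial complex to $\R^d$ is an
\emph{almost embedding} if disjoint simplices have disjoint images.
For a complex of dimension $k \ne 2$, almost embeddability in $\R^{2k}$ is
equivalent to embeddability, and both are equivalent to the vanishing of an
obstruction introduced by van Kampen \cite{vK}.  This is the Hanani--Tutte
theorem when $k=1$, and is due to Shapiro and Wu when $k \ge 3$.  The
obstruction can be tested in polynomial time (see \cite{MTW}).

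When $k=2$, Freedman, Krushkal and Teichner \cite{FKT} found a complex with
vanishing obstruction that does not embed in $\R^4$.  Building on their example,
Matou\v{s}ek, Tancer and Wagner \cite{MTW} proved that embeddability of
$2$-complexes in $\R^4$ is NP-hard, and Skopenkov and Tancer \cite{ST} proved
the same for almost embeddability.  These results leave open whether either
problem can be solved by any algorithm.

Our main result (Theorem \ref{mainthm}) reduces Hilbert's tenth problem over
$\Q$ to almost embeddability of $2$-complexes in $\R^4$.  By the recent
preprint \cite{H10Q}, it follows that the latter problem is undecidable.
Our second result (Theorem \ref{linkthm}) concerns genuine embeddings, and does
not depend on \cite{H10Q}.  It says that once finitely many linking numbers of
an embedded $2$-complex are prescribed, the possible values of one further
linking number can form any recursively enumerable set.

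The proofs use linking numbers as unknowns.  Given two disjoint singular
$2$-spheres in $\R^4$, every loop in their complement has a linking vector in
$\Z^2$.  These vectors are subject to two kinds of relation:
\begin{itemize}
\item the vectors of the boundary circles of a pair of pants add up to zero;
\item the vectors of two loops on a torus are linearly dependent.
\end{itemize}
As in von Staudt's constructions in projective geometry, sums and parallels are
enough to express any polynomial equation, provided that we have two independent
vectors to serve as a frame.  We obtain a frame from van Kampen's theorem,
in the manner of \cite{FKT}.

The closest earlier work is that of Filakovsk\'y, Wagner and Zhechev \cite{FWZ},
who proposed encoding Diophantine equations in the linking numbers of embedded
complexes of high dimension.  Their argument requires certain linking numbers
to equal $\pm1$.  Van Kampen's method shows only that these numbers are odd,
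and for almost embeddings every odd value occurs; see \cite{Sk,KS}.  We accept
this ambiguity, and that is why rational points appear in our theorem.  The
relation on a torus is a consequence of the Arnold relation, which was used to
obstruct embeddings of $2$-complexes by Arone and Krushkal \cite{AK}.
Quadratic Diophantine equations also arise in the work of Schneiderman and
Teichner \cite{SchT} on making $2$-spheres disjoint in a $4$-manifold.

We do \emph{not} determine whether embeddability of $2$-complexes in $\R^4$,
with no side conditions, is decidable.  The almost embeddings that we construct
have double points, and we have no bound on their number.

Here is the plan.  We fix notation in \S\ref{nota} and state the results in
\S\ref{statement}.  In \S\ref{systems} we put Diophantine equations into a
convenient form.  In \S\ref{circuits} we introduce certain complexes built from
tori and pairs of pants, and in \S\ref{vectors} we study their linking vectors.
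In \S\ref{patterns} we show that an arbitrary list of disjointness conditions
can be converted into an almost embedding problem.  The frame is constructed in
\S\ref{frame}, and \S\ref{pfsect} completes the proofs.

\section{Setting and notation}
\label{nota}

By a \emph{complex} we mean a finite simplicial complex of dimension at most
$2$, which we identify with its underlying polyhedron.  A piecewise linear (PL)
map from a complex to $\R^4$ is \emph{generic} if it is injective apart from
finitely many transverse double points, whose preimages lie in the interiors of
triangles.  Every continuous map is a uniform limit of generic ones.

Suppose $f$ is a continuous map from a complex to $\R^4$, and $M,N$ are
subcomplexes with $f(M) \cap f(N) = \emptyset$.  Let
$$
\omega(M,N) \in H^3(M \times N;\Z)
$$
be the pullback of the orientation class of $S^3$ under
$(x,y) \mapsto (f(x)-f(y))/|f(x)-f(y)|$.  If $N = S$ is an oriented $2$-sphere
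and $c$ is a $1$-cycle in $M$, the \emph{linking number} $\lk(c,S)$ is the value
of $\omega(M,S)$ on $c \times [S]$.  It depends only on the class of $c$ in
$H_1(M)$.  Up to a fixed sign, it is the intersection number of $f(S)$ with any
singular $2$-chain bounded by $f(c)$.

When two oriented spheres $S_1,S_2$ are given, we call
$$
v_f(c) := \bigl(\lk(c,S_1),\lk(c,S_2)\bigr) \in \Z^2
$$
the \emph{linking vector} of $c$.

\section{Statement of the results}
\label{statement}

\begin{thm}
\label{mainthm}
There is an algorithm that, given a polynomial $P \in \Z[t_1,\ldots,t_r]$,
produces a complex $K_P$ for which the following are equivalent:
\begin{enumerate}
\item $P$ has a zero in $\Q^r$;
\item $K_P$ has an almost embedding in $\R^4$;
\item $K_P$ has a generic PL almost embedding in $\R^4$.
\end{enumerate}
\end{thm}

The next theorem is the main result of a recent preprint.  We use it only to
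deduce Corollary \ref{maincor}.

\begin{thm}[\cite{H10Q}]
\label{h10q}
No algorithm decides whether a given polynomial with integer coefficients, in
any number of variables, has a rational zero.
\end{thm}

\begin{cor}
\label{maincor}
No algorithm decides whether a given finite $2$-dimensional simplicial complex
has an almost embedding in $\R^4$.
\end{cor}

For embeddings we will prove the following.

\begin{thm}
\label{linkthm}
Let $\E \subset \Z$ be recursively enumerable.  There is a complex $K$,
containing disjoint oriented $2$-spheres $S_1,S_2$ and oriented circles
$c_1,\ldots,c_m$ that avoid them, with the following property.  An integer $n$
lies in $\E$ if and only if there is a PL embedding $f : K \to \R^4$ such that
\begin{equation}
\label{prescribed}
v_f(c_1) = (1,0), \quad v_f(c_2) = (0,1), \quad v_f(c_3) = (n,0), \quad
v_f(c_j) = 0 \text{ for $j > 3$}.
\end{equation}
The same holds with ``topological embedding'' or ``almost embedding'' in place
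of ``PL embedding''.
\end{thm}

Taking for $\E$ a set that is not recursive gives a single complex for which the
existence of an embedding with prescribed linking numbers is undecidable.

\begin{rems}
(i) Van Kampen's obstruction is computable, and it vanishes for almost
embeddable complexes.  Hence the problem in Corollary \ref{maincor} remains
undecidable for complexes whose obstruction vanishes.

(ii) Whether a given subdivision of $K$ carries a simplexwise linear almost
embedding of $K$ is a first-order question over $\R$, so it is decidable by
Tarski's theorem.  Thus Corollary \ref{maincor} shows that the size of the
smallest such subdivision, when there is one, has no computable bound in terms
of $K$.
\end{rems}

\section{Diophantine systems}
\label{systems}

\begin{defn}
A \emph{system} in the unknowns $x_1,\ldots,x_n$ is a finite set of equations of
the forms
$$
x_i + x_j = x_k, \qquad x_i x_j = x_k \qquad (0 \le i,j,k \le n),
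$$
where $x_0$ stands for the constant $1$.
\end{defn}

Any finite set of polynomial equations over $\Z$ can be rewritten as a system.
To do this, introduce a new unknown for each intermediate value in the
evaluation of the polynomials, and express $x_i = 0$ as $x_i + x_i = x_i$.  The
new unknowns are integer polynomials in the old ones, so this changes neither
the integral nor the rational solutions.

The following lemma rests on a device of R.\ M.\ Robinson
(see \cite[\S7.4]{Mat}).

\begin{lem}
\label{robinson}
Given $P \in \Z[t_1,\ldots,t_r]$, one can compute a system $\Sigma_P$ such that:
\begin{enumerate}
\item if $P$ has a rational zero, then $\Sigma_P$ has an integral solution;
\item if $\Sigma_P$ has a rational solution, then $P$ has a rational zero.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $d \ge \max(1,\deg P)$ and let
$H(q,y_1,\ldots,y_r) := q^d P(y_1/q,\ldots,y_r/q)$.  Consider the homogeneous
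equations
\begin{equation}
\label{homog}
H(q,y) = 0, \qquad u^2 - 2w^2 = q^2, \qquad
u^2 = \sum_{i=1}^r y_i^2 + \sum_{i=1}^4 z_i^2.
\end{equation}
Write $\xi_1,\ldots,\xi_s$ for the unknowns in \eqref{homog}.  Let $\Sigma_P$ be
the system obtained from \eqref{homog} and the further equation
$\sum_i \rho_i\xi_i = 1$, in which the $\rho_i$ are new unknowns.

Suppose $P(y/q) = 0$, with integers $y_i$ and $q \ne 0$.  Take for $(u,w)$ the
product of $q$ with a solution of Pell's equation $U^2-2W^2 = 1$, so large that
$u^2 \ge \sum y_i^2$.  Lagrange's theorem supplies the $z_i$.  After dividing
this nonzero solution of \eqref{homog} by the greatest common divisor of its
coordinates, we can solve for integers $\rho_i$.  This proves (i).

Now take a rational solution of $\Sigma_P$.  If $q = 0$, then the second
equation of \eqref{homog} gives $u = w = 0$, and the third shows that all the
$\xi_i$ vanish.  This contradicts $\sum \rho_i\xi_i = 1$.  So $q \ne 0$ and
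$P(y/q) = 0$.
\end{proof}

\section{Circuits}
\label{circuits}

\begin{defn}
A \emph{circuit} is a sequence of oriented circles $C_1,\ldots,C_N$, together
with a \emph{gate} for each $k \ge 3$.  The gate is a formal expression of one
of two kinds:
\begin{enumerate}
\item a \emph{sum gate} $C_k = C_i \pm C_j$, with a specified sign and with
inputs $C_i,C_j$, where $i,j < k$;
\item a \emph{torus gate} $C_k \parallel C_i$, with input $C_i$, where $i < k$.
\end{enumerate}
The \emph{complex $Z$ of the circuit} is obtained from the disjoint union of the
$C_k$ as follows.  For each sum gate, attach a pair of pants by homeomorphisms
from its three boundary circles to $C_i$, $C_j$ and $C_k$, in such a way that it
gives the relation $[C_k] = [C_i] \pm [C_j]$.  For each torus gate, take a new
torus $T = S^1 \times S^1$ with its oriented circles $p = S^1 \times \{1\}$ and
$q = \{1\} \times S^1$.  Join $C_i$ to $p$ by one annulus, and $q$ to $C_k$ by
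another, so that $[p] = [C_i]$ and $[q] = [C_k]$.
\end{defn}

The circuit determines $Z$ up to PL homeomorphism, and a triangulation of $Z$
can be computed from the list of gates.

\begin{defn}
A \emph{labelling} of a circuit is a choice of vectors $v(C_k) \in \Z^2$ such
that
\begin{align*}
v(C_k) &= v(C_i) \pm v(C_j) &&\text{for every sum gate $C_k = C_i \pm C_j$},\\
\det\bigl(v(C_i),v(C_k)\bigr) &= 0 &&\text{for every torus gate $C_k \parallel C_i$}.
\end{align*}
A labelling is \emph{standard} if $v(C_1) = (1,0)$, $v(C_2) = (0,1)$, and
$v(C_k) \in \Z\, v(C_i)$ for every torus gate $C_k \parallel C_i$.
\end{defn}

Thus a standard labelling amounts to a free choice of one integer multiplier at
each torus gate.

\begin{prop}
\label{encode}
Given a system $\Sigma$ in $x_1,\ldots,x_n$, one can compute a circuit, with
distinguished circles $A_1,\ldots,A_n$ and a distinguished set of ``test
circles'', such that the following hold.
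\begin{enumerate}
\item
For every integral solution $(x_i)$ of $\Sigma$, there is a standard labelling
that vanishes on the test circles and has $v(A_i) = (x_i,0)$.
\item
Suppose $v$ is a labelling that vanishes on the test circles, and
$v(C_1),v(C_2)$ are linearly independent.  Then $v(A_i) = x_i\,v(C_1)$ for a
rational solution $(x_i)$ of $\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Add the trivial equations $x_ix_0 = x_i$ $(1 \le i \le n)$ to $\Sigma$.  Put
$A_0 := C_1$ and $B_0 := C_2$, and for $1 \le i \le n$ introduce circles
$$
A_i \parallel A_0, \qquad B_i \parallel B_0.
$$
For each equation $x_i + x_j = x_k$, use two sum gates to form a test circle
$A_i + A_j - A_k$.  For each equation $x_ix_j = x_k$, introduce circles
$$
E = A_0 + B_j, \qquad E' \parallel E,
$$
and use two sum gates to form a test circle $E' - A_i - B_k$.

For (i), take the multiplier $x_i$ at the gates that define $A_i$ and $B_i$.
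For the equation $x_ix_j = x_k$, take the multiplier $x_i$ at the gate that
defines $E'$.  Then $v(E') = (x_i,x_ix_j) = v(A_i) + v(B_k)$, and all the test
circles have label zero.

For (ii), write $a := v(C_1)$ and $b := v(C_2)$.  The torus gates give
$v(A_i) = x_ia$ and $v(B_i) = y_ib$ with $x_i,y_i \in \Q$ and $x_0 = y_0 = 1$.
The tests of the first kind show that the $x_i$ satisfy the additive equations.
Consider an equation $x_ix_j = x_k$.  Since $v(E) = a + y_jb$ is nonzero, we have
$v(E') = \lambda(a + y_jb)$ for some $\lambda \in \Q$.  The test gives
$\lambda(a + y_jb) = x_ia + y_kb$, so
$$
x_iy_j = y_k.
$$
Applied to the equations $x_ix_0 = x_i$, this shows that $y_i = x_i$ for all $i$.
Hence the $x_i$ satisfy the multiplicative equations too.
\end{proof}

\section{Linking vectors of circuits}
\label{vectors}

Fix a circuit, with complex $Z$, and two oriented $2$-spheres $S_1,S_2$.  In this
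section we show that linking vectors always form a labelling, and that every
standard labelling comes from an embedding.

\begin{prop}
\label{necessary}
Suppose $f : Z \sqcup S_1 \sqcup S_2 \to \R^4$ is continuous, and $f(Z)$,
$f(S_1)$, $f(S_2)$ are pairwise disjoint.  Then $v_f$ is a labelling.
\end{prop}

\begin{proof}
The relation at a sum gate holds because $v_f$ is a homomorphism on $H_1(Z)$.

Let $T$ be the torus of a gate $C_k \parallel C_i$.  Then $f$ maps
$T \times S_1 \times S_2$ to the space of ordered triples $(z_0,z_1,z_2)$ of
distinct points of $\R^4$.  On that space, let $\omega_{ab}$ be the pullback of
the orientation class of $S^3$ under $(z_a-z_b)/|z_a-z_b|$.  The Arnold relation
\cite{Arnold,Cohen} states that
$$
\omega_{01}\,\omega_{12} + \omega_{12}\,\omega_{20} + \omega_{20}\,\omega_{01} = 0.
$$
The pullback of $\omega_{12}$ to $T \times S_1 \times S_2$ comes from
$H^3(S_1 \times S_2) = 0$.  Therefore the product of the pullbacks of
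$\omega(T,S_1)$ and $\omega(T,S_2)$ is zero.

By the K\"unneth formula, for $e = 1,2$ we have
$\omega(T,S_e) = \alpha_e \times s_e$, where $s_e \in H^2(S_e)$ is the orientation
class and $\alpha_e \in H^1(T)$ is the homomorphism $c \mapsto \lk(c,S_e)$.
Thus $(\alpha_1 \cup \alpha_2) \times s_1 \times s_2 = 0$, and so
$$
0 = \langle \alpha_1 \cup \alpha_2, [T] \rangle
  = \alpha_1(p)\alpha_2(q) - \alpha_2(p)\alpha_1(q)
  = \det\bigl(v_f(C_i),v_f(C_k)\bigr). \qedhere
$$
\end{proof}

\begin{prop}
\label{movie}
For every standard labelling $v$, there is a PL embedding
$f : Z \sqcup S_1 \sqcup S_2 \to \R^4$ with $v_f(C_k) = v(C_k)$ for all $k$.
\end{prop}

\begin{proof}
Write $\R^4 = \R^3 \times \R$ and regard the last coordinate as time.  Choose
disjoint discs $D_1,D_2 \subset \R^3$, with boundaries $O_1,O_2$, and let
$f(S_e)$ be the boundary of $D_e \times [0,N+1]$.  Put
$U := \R^3 - (O_1 \cup O_2)$.  With suitable orientations, if $J \subset U$ is a
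knot and $0 < t < N+1$, then the linking vector of $J \times \{t\}$ is the pair
of classical linking numbers of $J$ with $O_1$ and $O_2$.

We describe $f(Z) \subset U \times (0,N+1)$ by its cross-sections, which are
links in $U$ except at finitely many times.  The circle $C_k$ will be a knot
$J_k$ at time $k$, with linking vector $v(C_k)$.  Components that are not
mentioned in a step stay fixed during that step.

\smallskip\noindent
\emph{Starting.}  For $k = 1,2$, a small meridian $J_k$ of $O_k$ appears at time
$k$.

\smallskip\noindent
\emph{Copying.}  Suppose $C_k$ occurs $r \ge 0$ times as an input of a gate.
Choose a thin annulus $J_k \times [0,r+1]$ in $U$, with $J_k \times \{0\} = J_k$,
that misses the other components.  Attach to $J_k$ the $r$ annuli
$$
\{((x,es),\,k+s/3) : x \in J_k,\ 0 \le s \le 1\}, \qquad 1 \le e \le r.
$$
They meet only along $J_k \times \{k\}$.  At time $k+1/3$, the knot $J_k$ has
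been replaced by $r$ parallel copies, one reserved for each of its uses.

\smallskip\noindent
\emph{Sum gates.}  Suppose $C_k = C_i \pm C_j$.  At time $k-1/3$, join the
reserved copies of $J_i$ and $J_j$ by an embedded band in $U$ that meets the link
only in its two ends.  Choose the band to be compatible with the orientations of
$J_i$ and $\pm J_j$.  Continue with the band sum, and call it $J_k$.  The two
incoming annuli, the band and the outgoing annulus together form the required
pair of pants, and $J_k$ has linking vector $v(C_i) \pm v(C_j)$.

\smallskip\noindent
\emph{Torus gates.}  Suppose $C_k \parallel C_i$ and $v(C_k) = m\,v(C_i)$.  Let
$V \subset U$ be a thin tubular neighbourhood of the reserved copy of $J_i$.
Between times $k-2/3$ and $k-1/3$, move this copy by an isotopy in $V$ to a
longitude $p$ of $T := \partial V$.  At time $k-1/3$, include the whole torus
$T$.  Let $\mu$ be a meridian of $V$, and let $q \subset T$ be a simple closed
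curve in the class $m[p] + [\mu]$ that crosses $p$ exactly once.  Continue with
$J_k := q$.  The triple $(T,p,q)$ is homeomorphic to the standard one.  Since $q$
is homologous to $mp$ in $V$, the knot $J_k$ has linking vector $m\,v(C_i)$.

\smallskip
The union of all the cross-sections is an embedded copy of $Z$ with the
required linking vectors.
\end{proof}

\section{Disjointness patterns}
\label{patterns}

The following notion is an analogue of weak realizability for graphs in the
plane \cite{Kr}.

\begin{defn}
A \emph{pattern} is a complex $X$ together with finitely many pairs $(M_i,N_i)$
of disjoint subcomplexes.  A \emph{realization} of the pattern is a continuous
map $f : X \to \R^4$ with $f(M_i) \cap f(N_i) = \emptyset$ for every $i$.
\end{defn}

\begin{prop}
\label{pattern}
Given a pattern, one can compute a complex $K$ such that:
\begin{enumerate}
\item if $K$ has an almost embedding in $\R^4$, then the pattern has a
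realization;
\item if the pattern has a realization, then $K$ has a generic PL almost
embedding in $\R^4$.
\end{enumerate}
\end{prop}

\begin{proof}
Call a pair $(\sigma,\tau)$ of triangles of $X$ \emph{free} if there is no $i$
such that one of them lies in $M_i$ and the other in $N_i$.  In particular
$(\sigma,\sigma)$ is free.  Subdivide $X$ so finely that we can choose, for each
free pair $(\sigma,\tau)$, a vertex $w_{\sigma\tau}$ whose closed star lies in
the interior of $\sigma$, with all these closed stars pairwise disjoint.  Choose
a triangle $\Delta_{\sigma\tau}$ of the subdivision that contains
$w_{\sigma\tau}$.

Let $K$ be obtained from the subdivision by identifying $w_{\sigma\tau}$ with
$w_{\tau\sigma}$ for every free pair.  Because the closed stars are disjoint,
$K$ is a simplicial complex.  Let $\pi : X \to K$ be the quotient map.

If $w_{\sigma\tau} \in M_i$ and $w_{\tau\sigma} \in N_i$, then
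$\sigma \subset M_i$ and $\tau \subset N_i$, which is impossible for a free pair.
So $\pi(M_i)$ and $\pi(N_i)$ are disjoint subcomplexes of $K$.  Hence, for any
almost embedding $g$ of $K$, the map $g \circ \pi$ is a realization.  This proves
(i).

For (ii), let $f$ be a realization.  The disjointness conditions are open, so we
may suppose that $f$ is generic for the original triangulation of $X$.  If a
double point has its preimages in $\sigma$ and $\tau$, then $(\sigma,\tau)$ is
free.

We can also arrange that every free pair with $\sigma \ne \tau$ has at least one
double point.  To do so, choose an arc from a point of $f(\mathrm{int}\,\sigma)$
to a point of $f(\mathrm{int}\,\tau)$, with endpoints that are not double points
and with interior disjoint from $f(X)$.  Such an arc exists because $f(X)$ has
codimension two.  Push a small disc of $\sigma$ along the arc and through $\tau$.
This finger move creates two transverse double points between $\sigma$ and
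$\tau$, and no others.  For each free pair with $\sigma \ne \tau$, select one of
the double points between $\sigma$ and $\tau$, making the same selection for
$(\sigma,\tau)$ and $(\tau,\sigma)$.

The PL homeomorphisms of a disc that fix the boundary act transitively on tuples
of distinct interior points.  So there is a PL homeomorphism $h$ of $X$, fixing
the original $1$-skeleton and preserving each triangle, with the following
properties.
\begin{itemize}
\item For each free pair with $\sigma \ne \tau$, the preimage in $\sigma$ of the
selected double point is sent to $w_{\sigma\tau}$.
\item For each free pair, including those with $\sigma = \tau$, all other
preimages in $\sigma$ of double points between $\sigma$ and $\tau$ are sent into
the interior of $\Delta_{\sigma\tau}$.
\end{itemize}
By the first property, $f \circ h^{-1} = g \circ \pi$ for a PL map
$g : K \to \R^4$.  By the second, $g$ is generic, and two distinct points with
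the same image lie in the interiors of $\Delta_{\sigma\tau}$ and
$\Delta_{\tau\sigma}$ for some free pair.  These triangles have a common vertex
in $K$.  Thus $g$ is an almost embedding.
\end{proof}

\section{Forcing a nonzero linking number}
\label{frame}

Let $G$ be the $2$-skeleton of the simplex with vertices $0,1,\ldots,6$, with the
interior of the triangle $012$ removed.  Let $\gamma \subset G$ be the boundary
of that triangle, and let $S \subset G$ be the boundary of the tetrahedron
$3456$.  Note that $\gamma$ is null-homologous in $G$, since it bounds the union
of the triangles $013$, $123$ and $023$.

The next lemma is well known (see \cite{FKT,ST}).  We recall the proof.

\begin{lem}
\label{odd}
\begin{enumerate}
\item For every almost embedding of $G$ in $\R^4$, the integer $\lk(\gamma,S)$ is
odd.
\item There is a topological embedding $f : G \to \R^4$ such that
$\lk(\gamma,S) = \pm1$, and such that every loop in $\R^4 - f(S)$ that has
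linking number zero with $f(S)$ is null-homotopic in $\R^4 - f(S)$.
\end{enumerate}
\end{lem}

\begin{proof}
Van Kampen \cite{vK} proved that for a generic map from the full $2$-skeleton of
the $6$-simplex to $\R^4$, the total number of double points between disjoint
triangles is odd.  Given an almost embedding of $G$, extend it over the triangle
$012$ and perturb it slightly to make it generic.  The only double points that
are counted lie between this triangle and the four faces of $S$.  Their number
is congruent to $\lk(\gamma,S)$ modulo $2$.  This proves (i).

For (ii), work in $S^4 = (\R^2 \times \R^2) \cup \{\infty\}$.  Place $0,1,2$ at
the vertices of an equilateral triangle centred at the origin of
$\R^2 \times \{0\}$, and place $3,4,5$ in the same way in $\{0\} \times \R^2$.
The boundary of the convex hull $Q$ of these six points is the join of the
boundaries of the two triangles.  It contains every edge on the six vertices,
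and every triangle other than $012$ and $345$.  Map $345$ linearly into $Q$.  Put
the vertex $6$ at $\infty$, and map the simplices that contain $6$ along rays
going radially outward from $\partial Q$.

This is an embedding of $G$, and the image of $S$ is
$(\{0\} \times \R^2) \cup \{\infty\}$.  The complement of this sphere is
$(\R^2 - \{0\}) \times \R^2$, whose fundamental group is infinite cyclic and
generated by $\gamma$.  Deleting a point outside the image of $G$ turns $S^4$
into $\R^4$ and does not change this fundamental group.
\end{proof}

\section{Proofs of Theorems \ref{mainthm} and \ref{linkthm}}
\label{pfsect}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $\Sigma_P$ be the system of Lemma \ref{robinson}, and let $Z$ be the complex
of the circuit attached to it by Proposition \ref{encode}.  For $e = 1,2$, take
a copy $(G_e,\gamma_e,S_e)$ of $(G,\gamma,S)$ and identify $\gamma_e$ with
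$C_e \subset Z$.  Orient $S_e$ so that the linking number in Lemma \ref{odd}(ii)
is $+1$.  Along each test circle $C$, attach two discs $D_{C,1}$ and $D_{C,2}$.
Triangulate the resulting space $X$ so that all these pieces, and the simplices
of $G_1$ and $G_2$, are subcomplexes.  Consider the pattern on $X$ that consists
of the following pairs:
\begin{enumerate}
\item[(a)] all pairs of disjoint simplices of $G_e$, for $e = 1,2$;
\item[(b)] the pair $(G_1,G_2)$;
\item[(c)] the pair $(Z, S_1 \cup S_2)$;
\item[(d)] the pairs $(D_{C,e},S_e)$, for every test circle $C$ and $e = 1,2$.
\end{enumerate}
Let $K_P$ be the complex attached to this pattern by Proposition \ref{pattern}.
Every step in its construction is effective.  By Proposition \ref{pattern}, it is
enough to show that the pattern has a realization if and only if $P$ has a
rational zero.

Suppose $f$ is a realization.  By (b), (c) and Proposition \ref{necessary}, $v_f$
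is a labelling, and by (d) it vanishes on the test circles.  By (a) and Lemma
\ref{odd}(i), $\lk(C_1,S_1)$ and $\lk(C_2,S_2)$ are odd.  Since $C_e$ is
null-homologous in $G_e$, condition (b) gives $\lk(C_1,S_2) = \lk(C_2,S_1) = 0$.
So $v_f(C_1)$ and $v_f(C_2)$ are linearly independent.  Proposition
\ref{encode}(ii) now gives a rational solution of $\Sigma_P$, and Lemma
\ref{robinson}(ii) gives a rational zero of $P$.

Conversely, suppose $P$ has a rational zero.  By Lemma \ref{robinson}(i) and
Proposition \ref{encode}(i), there is a standard labelling $v$ that vanishes on
the test circles.  Define $f$ on $G_1$ and $G_2$ to be two translates, with
disjoint images, of the embedding of Lemma \ref{odd}(ii).  Then (a) and (b) hold,
and $v_f(C_e) = v(C_e)$ for $e = 1,2$.

We extend $f$ over $Z$ one gate at a time, with values in the path-connected
space $Y := \R^4 - f(S_1 \cup S_2)$.
\begin{itemize}
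\item At a sum gate $C_k = C_i \pm C_j$, the pair of pants retracts onto the
union of its two input circles and an arc between them.  Compose this retraction
with the given maps on the circles and any connecting path in $Y$.
\item At a torus gate $C_k \parallel C_i$ with multiplier $m$, let
$g : S^1 \to Y$ be the loop $f|_{C_i}$.  Map the torus by
$(s,t) \mapsto g(st^m)$, and map the two annuli by constant homotopies.
\end{itemize}
In both cases $v_f(C_k) = v(C_k)$.  Thus (c) holds and $v_f = v$.

In particular, each test circle $C$ has linking number zero with $S_e$.  By Lemma
\ref{odd}(ii), $f|_C$ extends to a map $D_{C,e} \to \R^4 - f(S_e)$.  These
extensions satisfy (d), so $f$ is a realization.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linkthm}]
The theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat} says that
every recursively enumerable subset of $\Z$ is the projection of the set of
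integral zeros of a polynomial.  So there is a system $\Sigma$ such that $\E$ is
the set of values of $x_1$ at its integral solutions.  Let $Z$ be the complex of
the circuit attached to $\Sigma$ by Proposition \ref{encode}, and put
$K := Z \sqcup S_1 \sqcup S_2$.  Take $c_1 := C_1$, $c_2 := C_2$, $c_3 := A_1$,
and let $c_4,\ldots,c_m$ be the test circles.

If $n \in \E$, then Propositions \ref{encode}(i) and \ref{movie} give a PL
embedding that satisfies \eqref{prescribed}.

Conversely, suppose $f$ is an almost embedding of $K$ that satisfies
\eqref{prescribed}.  Then $Z$, $S_1$ and $S_2$ have pairwise disjoint images, so
$v_f$ is a labelling by Proposition \ref{necessary}.  By Proposition
\ref{encode}(ii), there is a rational solution of $\Sigma$ with
$v_f(A_i) = (x_i,0)$ for all $i$.  Linking numbers are integers, so this solution
is integral, and $x_1 = n$.  Hence $n \in \E$.  Since every PL or topological
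embedding is an almost embedding, this proves all three forms of the theorem.
\end{proof}

\end{document}
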